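\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\pa}{\partial}
\newcommand{\WF}{\operatorname{WF}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\title[The wave trace without noncoincidence]{The wave trace of a Birkhoff billiard without the noncoincidence condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

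\begin{document}

\begin{abstract}
The trace formula of Marvizi--Melrose and Vig describes the wave trace of a smooth, strictly convex planar domain near the lengths of its periodic $j$-gons, under a noncoincidence condition. We determine what remains true without that condition. For every such domain the formula holds, with an explicit principal symbol, for all but $J^{o(1)}$ of the integers $j\le J$. It follows that the Marvizi--Melrose invariants are always determined by the Dirichlet spectrum. The bound is optimal: for any set of integers of this size there is a domain for which the formula fails at all large elements of the set. In particular, the noncoincidence condition can fail. We also construct a domain whose wave trace is $C^\infty$ near the lengths of all its periodic $j$-gons for infinitely many $j$, so that the Poisson relation is a strict inclusion.
\end{abstract}

\maketitle

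\section{Introduction}

\noindent The aim of this paper is to remove the dynamical hypothesis from the wave trace formula for nearly glancing billiard orbits, to the full extent that this is possible. By a \emph{table} we mean a bounded domain $\Omega\subset\R^2$ whose boundary is smooth and has positive curvature $\kappa$. Let $\ell$ be its perimeter, let $\lambda_k^2$ be its Dirichlet eigenvalues, and let
\[
w(t)=\operatorname{Tr}\cos t\sqrt{-\Delta}=\sum_k\cos t\lambda_k .
\]
A periodic billiard orbit, possibly an iterate, has \emph{type} $(m,n)$ if it has $n$ chords and winding number $m\le n/2$. We write $t_j$ and $T_j$ for the least and greatest lengths of orbits of type $(1,j)$. The intervals $[t_j,T_j]$ accumulate at $\ell$ from below.

Marvizi and Melrose \cite{MM} expressed $w$ near $[t_j,T_j]$ as an oscillatory integral over $\pa\Omega$, and the main trace formula of Vig \cite{Vig} gives its principal symbol. Both assume the \emph{noncoincidence condition}:
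\begin{equation}\label{NCC}
\text{for some $\epsilon>0$, no orbit of type $(m,n)$ with $m\ge2$ has length in }(\ell-\epsilon,\ell).
\end{equation}
It is conjectured in \cite{Vig} that every table satisfies \eqref{NCC}.

\begin{defi}
An integer $j$ is \emph{exceptional} for $\Omega$ if $[t_j,T_j]$ contains the length of a periodic orbit which is not of type $(1,j)$. The set of such integers is denoted by $\E(\Omega)$. A set $E\subset\N$ is \emph{sparse} if $\#(E\cap[1,J])=O(J^\epsilon)$ for every $\epsilon>0$.
\end{defi}

Condition \eqref{NCC} implies that $\E(\Omega)$ is finite. For large $j$, nearby boundary points with arclength coordinates $s,s'$ are joined by a unique billiard path which has $j$ chords and goes about once around $\Omega$ counterclockwise (Lemma \ref{loops}). Let $\Psi_j(s,s')$ be its length and put $\Psi_j(s)=\Psi_j(s,s)$. Let $\phi_0,\phi_j$ be the angles between the loop based at $s$ and the boundary at its two ends. Fix an origin in $\Omega$ and let $h=X\cdot N>0$, where $X$ is the position vector and $N$ is the outward unit normal.

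\begin{theo}\label{main}
Let $\Omega$ be any table.
\begin{enumerate}
\item[(a)] The set $\E(\Omega)$ is sparse.
\item[(b)] For all large $j\notin\E(\Omega)$, on a neighborhood of $[t_j,T_j]$ the wave trace is equal modulo $C^\infty$ to
\[
\sigma_j(t)=\Re\Big\{i^je^{i\pi/4}\int_{\pa\Omega}\int_1^\infty e^{i\lambda(\Psi_j(s)-t)}a_j(s,\lambda)\,d\lambda\,ds\Big\}.
\]
Here $a_j$ is a classical symbol of order $1/2$ with principal part
\[
\Big(\frac{2\lambda}{\pi^3}\Big)^{1/2}h(s)\,\big|\sin\phi_0\,\sin\phi_j\;\pa_s\pa_{s'}\Psi_j(s,s)\big|^{1/2}.
\]
\item[(c)] For these $j$, the singular support of $w$ in $[t_j,T_j]$ is exactly the set of lengths of orbits of type $(1,j)$.
\end{enumerate}
\end{theo}

\begin{rema}
The geometric factor in (b) is the one found in \cite{Vig}. The numerical constant and the phase factor differ from those printed in the arXiv version of that paper. Section \ref{disc} checks ours on the disc.
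\end{rema}

Both $t_j$ and $T_j$ have the same asymptotic expansion $\ell+\sum_{k\ge1}c_kj^{-2k}$ \cite{MM}. The numbers $c_k$ are the \emph{Marvizi--Melrose invariants}. They are equivalent to the Taylor coefficients at $0$ of Mather's $\beta$-function, and they were known to be spectral invariants among tables satisfying \eqref{NCC}.

\begin{coro}\label{spectral}
If two tables have the same Dirichlet spectrum, then for all $j$ outside a sparse set their orbits of type $(1,j)$ have the same set of lengths. In particular, they have the same Marvizi--Melrose invariants.
\end{coro}

For example, let $\Omega$ be a table isospectral to an ellipse of any eccentricity. Then $t_j=T_j$ for all $j$ outside a sparse set, and for these $j$ every point of $\pa\Omega$ is a vertex of an orbit of type $(1,j)$.

One would like to have (b) and (c) for all large $j$. The next two theorems show that this is false. The first says that (a) is the only restriction on how large $\E(\Omega)$ can be.

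\begin{theo}\label{sharp}
Let $E\subset\N$ be an infinite sparse set. There is a table such that, for all large $j\in E$, the number $T_j$ is also the length of an orbit of type $(2,4)$, and $w-\sigma_j$ is singular at $T_j$. In particular, this table does not satisfy \eqref{NCC}.
\end{theo}

The second says that at an exceptional $j$ the singularities can disappear altogether.

\begin{theo}\label{silent}
There is a table such that $w$ is $C^\infty$ on a neighborhood of $[t_j,T_j]$ for infinitely many $j$. In particular, infinitely many lengths of periodic orbits lie outside the singular support of $w$.
\end{theo}

\begin{rema}
The integers $j$ in Theorem \ref{silent} form a sparse set by Theorem \ref{main}. We do not prove that they can be prescribed as in Theorem \ref{sharp}. We also leave open whether isospectral tables have the same $T_j$ for \emph{all} large $j$.
\end{rema}

\subsection{Schematic outline}
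Section \ref{background} reviews earlier work and Section \ref{billiards} collects estimates for nearly glancing orbits. In Section \ref{counting} we prove Theorem \ref{main}(a). The point is that the interfering lengths are critical values of finitely many smooth functions, so they form a set of box dimension $0$, while $\{T_j\}$ has box dimension $1/3$. Section \ref{parametrix} gives a parametrix for $w$ on $(0,\ell)$, from which we derive the rest of Theorem \ref{main} and Corollary \ref{spectral} in Section \ref{computing}. In Section \ref{coincidences} we build a table having two families of iterated bouncing ball orbits of length $\ell$, and prove Theorem \ref{sharp}. In Section \ref{cancellations} we use these families to cancel all wave invariants of the $j$-gons, which proves Theorem \ref{silent}.

\section{Background}\label{background}

\noindent The Poisson relation of Andersson and Melrose \cite{AM} says that the positive singular support of $w$ lies in the closure of the set of lengths of periodic orbits. Guillemin and Melrose \cite{GM} computed the singularity due to a nondegenerate orbit. For generic tables the inclusion is an equality \cite{PS}.

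The study of $w$ near $\ell$ began with \cite{MM} and was continued in \cite{Po}, \cite{Vig} and \cite{HZ}. Condition \eqref{NCC} is known to hold generically, near discs, and for ellipses and other analytic tables; see \cite{Vig2} for a recent account. Hezari and Zelditch \cite{HZ} proved the conclusions of Theorem \ref{main}(b),(c) for nearly circular tables and all $j\geq 2$, as a step in showing that ellipses of small eccentricity are spectrally determined. Thus the form of the integral in (b), and the absence of cancellation within it, are known. What is new in Theorem \ref{main} is that it applies to every table. The tool for this is Yomdin's quantitative version of Sard's theorem.

\begin{theo}[\cite{Yo}]\label{yomdin}
Let $f$ be a real $C^\infty$ function near a compact set $C\subset\R^n$, and let $\epsilon>0$. As $\delta\to0$, the set $f(C\cap\{df=0\})$ can be covered by $O(\delta^{-\epsilon})$ intervals of length $\delta$.
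\end{theo}

The converse problem of prescribing critical values was studied by Bates and Norton \cite{BN}. The proof of Theorem \ref{sharp} uses a bump construction of that kind.

The closest result to Theorem \ref{silent} is due to Koval and Vig \cite{KV}. For each finite $N$, they perturb an ellipse so that $w$ is $C^N$ near some length, and they leave the $C^\infty$ case open. We take from them the idea of cancelling with nearly degenerate orbits that carry four different Maslov factors. We reach infinite order by using the fact, central to Zelditch's work \cite{Ze}, that each wave invariant is affine in the highest derivative of the boundary that it involves. Unlike the tables of \cite{KV}, ours is not constructed as a perturbation of an ellipse.

\section{Billiards}\label{billiards}

\noindent Let $q(s)$ be the counterclockwise arclength parametrization of $\pa\Omega$. We also label boundary points by the angle $\theta$ of the normal. Then $h(\theta)$ is the support function, $h+h''=1/\kappa$ and $\ell=\int h\,d\theta$. We identify a table with its support function. Periodic orbits with $n$ chords are the critical points of
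\[
\LL_n(s_0,\dots,s_{n-1})=\sum_{i=1}^nl_i,\qquad l_i=|q(s_i)-q(s_{i-1})|>0,\quad s_n=s_0 .
\]
Changing $h$ by $u$ moves the point labelled $\theta$ by $u(\theta)$ in the normal direction, and also tangentially. So for a periodic orbit, or a billiard path with fixed endpoints, the first variation of the length is
\begin{equation}\label{variation}
\sum_i 2u(\theta_i)\sin\phi_i ,
\end{equation}
where the sum is over the reflections and $\phi_i$ is the angle with the boundary.

Put $L=\int\kappa^{2/3}ds$. In the Lazutkin coordinates $x=L^{-1}\int_0^s\kappa^{2/3}$ and $y=4L^{-1}\kappa^{-1/3}\sin(\phi/2)$, the billiard map near $y=0$ is
\begin{equation}\label{laz}
\beta(x,y)=\big(x+y+y^3f(x,y),\;y+y^4g(x,y)\big)
\end{equation}
with $f,g$ smooth \cite[\S14]{La}. The next two lemmas use only finitely many derivatives of $f$ and $g$. Hence there is an integer $K\geq4$, fixed from now on, such that their constants depend only on a bound for $\|h\|_{C^K}$ and a positive lower bound for $h+h''$. If $h$ depends on a parameter, with a joint $C^K$ bound, then the $C^4$ estimates include derivatives in that parameter.

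\begin{lemm}\label{loops}
There is $j_0$ such that for $j\ge j_0$ and $|x'-x|\le1/4$, exactly one billiard path with $j$ chords has a lift going from $x$ to $x'+1$. It depends smoothly on $(x,x')$, and its points $(x_i,y_i)$ satisfy $\pa x_i/\pa y_0>0$ for $1\le i\le j$. For $x'=x$,
\begin{gather}
x_i=x+i/j+O(j^{-2}),\qquad y_i=1/j+O(j^{-3})\qquad\text{in }C^4,\label{vertices}\\
\Psi_j=\ell-\frac{L^3}{24j^2}+O(j^{-4}).\label{lengths}
\end{gather}
The critical points of $\Psi_j(s)$ are exactly the vertices of the orbits of type $(1,j)$.
\end{lemm}

\begin{proof}
Some step of such a path advances $x$ by at most $2/j$, so $y=O(1/j)$ at that step. Since $|y_{i+1}-y_i|\le Cy_i^4$, the same bound holds at all steps. Put $Y=jy$. On bounded sets, \eqref{laz} reads $\beta(x,Y)=(x+Y/j,Y)+O(j^{-3})$ in $C^4$. The chain rule and the discrete Gronwall inequality give
\[
\beta^i(x,Y)=(x+iY/j,\,Y)+O(ij^{-3})\quad\text{in }C^4,\qquad 1\le i\le j .
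\]
This yields existence, uniqueness, $\pa x_i/\pa y_0>0$ and \eqref{vertices}.

A short arc of length $\Delta s$, with curvature $\kappa$ at its midpoint, exceeds its chord by
\[
\kappa^2\Delta s^3/24+O(\Delta s^5)=L^3\Delta x^3/24+O(\Delta x^5).
\]
Here $\Delta x=1/j+O(j^{-3})$, and summing gives \eqref{lengths}. Finally,
\begin{equation}\label{psiprime}
\Psi_j'(s)=\cos\phi_j-\cos\phi_0,
\end{equation}
which vanishes exactly when the loop is periodic.
\end{proof}

\begin{lemm}\label{bounded}
There is $n_0\ge j_0$ such that every periodic orbit with length at most $\ell$ and $n>n_0$ chords has type $(1,n)$. The chords of periodic orbits with at most $n_0$ chords have lengths bounded away from zero.
\end{lemm}

\begin{proof}
In the first case some chord has length at most $\ell/n$. As in the previous proof, all chords then have length $O(1/n)$. So an orbit of type $(m,n)$ has length $m\ell(1+O(n^{-2}))$, which forces $m=1$ for large $n$. In the second case, one very short chord would make all the chords very short, and the orbit could not close.
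\end{proof}

\begin{lemm}\label{flat}
For every $M$ we have $\|\Psi_j'\|_{C^1}=O(j^{-M})$. This holds uniformly when $h$ ranges over a $C^\infty$-bounded set on which $h+h''$ is bounded away from zero.
\end{lemm}

\begin{proof}
Lazutkin's higher order normal form \cite[Lemma 14.6]{La} is built from finitely many derivatives of $h$. It provides a smooth function $\zeta=y+O(y^2)$ such that $\zeta\circ\beta-\zeta$ is $y^{M+1}$ times a smooth function. Summing along the loop and using \eqref{vertices}, we get $\zeta(x,y_j)-\zeta(x,y_0)=O(j^{-M})$ in $C^1$. Hence $y_j-y_0=O(j^{-M})$ in $C^1$, and \eqref{psiprime} applies.
\end{proof}

\section{Proof of Theorem \ref{main}(a)}\label{counting}

\noindent Let $Z(\Omega)$ be the set of lengths of periodic orbits of $\Omega$ with at most $n_0(\Omega)$ chords. For use in Corollary \ref{spectral}, we allow two different tables in the following lemma.

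\begin{lemm}\label{sparse}
Let $\Omega,\Omega'$ be tables. The set of $j$ for which $[t_j(\Omega),T_j(\Omega)]$ meets $Z(\Omega')$ is sparse.
\end{lemm}

\begin{proof}
By Lemma \ref{bounded}, $Z(\Omega')$ consists of critical values of the finitely many functions $\LL_n$, $n\le n_0(\Omega')$, taken on compact sets near which these functions are smooth. By Theorem \ref{yomdin}, it is covered by $O(J^{4\epsilon})$ intervals of length $J^{-4}$. By \eqref{lengths}, for large $J$ the intervals $[t_j,T_j]$ with $J\le j\le2J$ are at distance at least $cJ^{-3}$ from one another. So each interval of the cover meets at most one of them. Summing over dyadic $J$ proves the lemma.
\end{proof}

For large $j$, \eqref{lengths} shows that $[t_j,T_j]$ contains no length of type $(1,n)$ with $n\ge j_0$ and $n\ne j$. By Lemma \ref{bounded}, if such a $j$ is exceptional then $[t_j,T_j]$ meets $Z(\Omega)$. Lemma \ref{sparse} now gives Theorem \ref{main}(a). \qed

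\section{A parametrix for the wave trace}\label{parametrix}

\noindent We need a formula for $w$ on $(0,\ell)$ that includes all orbits and records how the amplitude depends on the boundary. The formula below is of Balian--Bloch type \cite{BB,Ze}. We derive it using the reduction to the boundary employed in \cite{Vig}. For a configuration $(s_0,\dots,s_{n-1})$, let $\phi_i^-$ and $\phi_i^+$ be the angles that the arriving and departing chords make with the boundary at $s_i$.

\begin{prop}\label{BBprop}
For each $n\ge2$ there is a classical amplitude $A_n\sim\sum_{m\geq0}A_{n,m}\lambda^{-m}$ on the space of configurations with the following properties.
\begin{enumerate}
\item[(i)] $A_{n,m}$ is a universal smooth function of the derivatives of $q$ of order at most $2m+1$ at $s_0,\dots,s_{n-1}$, and
\[
A_{n,0}=h(s_0)\sin\phi_0^+\prod_{i=1}^n l_i^{-1/2}\sin\phi_i^- .
\]
\item[(ii)] Let $I\subset(0,\ell)$ be a compact interval. Let $\chi_n$ be a compactly supported cutoff equal to $1$ near the critical points of $\LL_n$ with values in $I$, and take $\chi_n=0$ if there are none. Then near $I$, modulo $C^\infty$,
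\[
w(t)\equiv\frac1\pi\Re\int_1^\infty e^{-i\lambda t}W(\lambda)\,d\lambda,\qquad
W=\sum_ne^{3\pi in/4}\Big(\frac{\lambda}{2\pi}\Big)^{n/2}\int e^{i\lambda\LL_n}\chi_nA_n\,ds_0\cdots ds_{n-1}.
\]
\end{enumerate}
\end{prop}

The sum is finite by Lemma \ref{bounded} and \eqref{lengths}.

\begin{proof}
\emph{Reduction to the boundary.} Let $u$ solve the wave equation in $\R\times\Omega$, with boundary value $f$ and with $u=0$ in the far past. Put $\Lambda f=\pa_Nu$. Expanding $u$ in real orthonormal eigenfunctions $u_k$ shows that, at time difference $t>0$, the kernel of $\Lambda$ is
\[
\Lambda(t,s,s')=-\sum_k\frac{\sin t\lambda_k}{\lambda_k}\,\pa_Nu_k(s)\,\pa_Nu_k(s').
\]
This is smooth in $(s,s')$ as a distribution in $t$. Rellich's identity $\int h|\pa_Nu_k|^2ds=2\lambda_k^2$ gives
\begin{equation}\label{rellich}
2w'(t)=\int_{\pa\Omega}h(s)\Lambda(t,s,s)\,ds,\qquad t>0 .
\end{equation}

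\emph{Localization.} Let $(\tau,\sigma)$ be dual to $(t,s)$. We use propagation of singularities for the Dirichlet problem (\cite{AM}, \cite[Theorem 24.5.3]{Ho}). It says that a point of $\WF(\Lambda f)$ either lies in $\WF(f)$ or is reached from $\WF(f)$ by a forward billiard trajectory. Covectors with $|\sigma|=|\tau|$ glide along the boundary, and those with $|\sigma|>|\tau|$ do not move. So only closed trajectories of length $t$ contribute to the singularity of \eqref{rellich} at $t$.

Closed gliding rays have length at least $\ell$. The periodic orbits with lengths near $I$ give a conically compact subset of the hyperbolic region $|\sigma|<|\tau|$. Choose a real pseudodifferential operator $Q$ which commutes with time translations, is microsupported in the hyperbolic region, and equals $1$ near that subset. Near $I$ we may replace $\Lambda$ by $\Lambda Q$ in \eqref{rellich}. In bounded time, the rays issuing from the microsupport of $Q$ make boundedly many reflections, all uniformly transversal.

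\emph{The reflected waves.} In the hyperbolic region the wave operator factors into two first order operators in the normal variable \cite{Ta}. Thus there are tangential pseudodifferential operators $R_\pm$ with the following property. On either side of the boundary, a wave whose singularities cross it inwards satisfies $\pa_Nu\equiv R_+u$ there, and a wave whose singularities cross it outwards satisfies $\pa_Nu\equiv R_-u$.

For time dependence $e^{-i\lambda t}$ with $\lambda>0$, and $\sigma=\lambda\xi$, the principal symbols of $R_\pm$ are $\mp i\lambda\sqrt{1-\xi^2}$. The lower terms are found recursively from the Laplacian in boundary normal coordinates. The term of order $\lambda^{1-m}$ is a polynomial in $\kappa,\dots,\kappa^{(m-1)}$ whose coefficients are smooth in $\xi$. Put $D=R_+-R_-$.

Let $V$ be the retarded single layer potential of the free wave equation. Use a cutoff in the time difference to write $V=V_0+V_1$, where $V_0$ is supported at times shorter than all the chords that occur. We use the same letters for boundary values. The wave $V_0f$ moves away from the boundary on both sides, so the jump relation for its normal derivative gives $DV_0\equiv1$. By convexity, the wave $V_1f$ is singular on the boundary only where a chord arrives from the inside. The Fourier transform in $t$ of its kernel there is
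\[
\tfrac i4H_0^{(1)}(\lambda l)\sim e^{i\pi/4}(8\pi\lambda l)^{-1/2}e^{i\lambda l}\big(1+O(\lambda^{-1})\big),\qquad l=|q(s)-q(s')|,
\]
with a complete expansion in powers of $(\lambda l)^{-1}$.

The free wave $VD\sum_{n\ge0}(-V_1D)^nQf$ has boundary value $Qf$ modulo $C^\infty$, because the sum telescopes. So on bounded time intervals it differs from the true solution by a smooth function. Taking normal derivatives gives
\[
\Lambda Q\equiv R_+Q+\sum_{n\ge1}(-DV_1)^nDQ .
\]
The first term is smooth for $t>0$. The term $n=1$ is smooth on the diagonal $s=s'$.

\emph{The amplitude.} By the formula for a pseudodifferential operator acting on an oscillatory function, the kernel of $-DV_1$ is
\[
e^{3\pi i/4}(\lambda/2\pi)^{1/2}e^{i\lambda l}\big(l^{-1/2}\sin\phi^-+O(\lambda^{-1})\big).
\]
The coefficient of $\lambda^{-m}$ in the bracket involves at most $m+1\le2m+1$ derivatives of $q$. The last factor $D$ acts in the same way on the variable $s_0$, and it contributes the leading factor $-2i\lambda\sin\phi_0^+$.

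Insert these kernels into \eqref{rellich}. Negative frequencies give the complex conjugate, since $\Lambda Q$ is real. Passing from $2w'$ to $w$ divides by $-2i\lambda$. This gives (i) and (ii), apart from the cutoffs. The microlocal cutoffs equal $1$ near the relevant critical points. Near $I$, the part of each integral away from these points is smooth in $t$, by integration by parts.
\end{proof}

\section{Computing the wave trace}\label{computing}

\subsection{Reduction to loops}
Let $H$ be the Hessian of $\LL_n$ in $s_1,\dots,s_{n-1}$, with $s_0$ fixed.

\begin{lemm}\label{reduce}
Consider a smooth family of billiard loops with $n$ chords, parametrized by the base point $s$, along which $H$ is negative definite. Let $\Psi(s,s')$ be the length of the nearby billiard path from $s$ to $s'$, and put $\Psi(s)=\Psi(s,s)$. A neighborhood of this family contributes to $W$ the term
\[
i^ne^{i\pi/4}\Big(\frac\lambda{2\pi}\Big)^{1/2}\int e^{i\lambda\Psi(s)}\chi(s)\,\alpha(s,\lambda)\,ds .
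\]
Here $\chi$ is a cutoff, and $\alpha$ is classical of order $0$ with
\[
\alpha_0=h\,|\sin\phi_0\sin\phi_n\,\pa_s\pa_{s'}\Psi|^{1/2}>0.
\]
\end{lemm}

\begin{proof}
Stationary phase in $s_1,\dots,s_{n-1}$ gives the factor $e^{-i\pi(n-1)/4}(2\pi/\lambda)^{(n-1)/2}|\det H|^{-1/2}$, and $e^{3\pi in/4}e^{-i\pi(n-1)/4}=i^ne^{i\pi/4}$. Put
\[
m_i=\pa_{s_{i-1}}\pa_{s_i}l_i=l_i^{-1}\sin\phi_{i-1}\sin\phi_i>0 .
\]
Along the loop, $A_{n,0}=h\,(\sin\phi_0\sin\phi_n\prod m_i)^{1/2}$. The matrix $H$ is tridiagonal, with off-diagonal entries $m_2,\dots,m_{n-1}$. By Cramer's rule,
\[
|\pa_s\pa_{s'}\Psi|=m_1m_n\,|(H^{-1})_{1,n-1}|=|\det H|^{-1}\prod_{i=1}^n m_i .\qedhere
\]
\end{proof}

The next lemma plays the role that Soga's theorem \cite{So} plays in \cite{HZ}.

\begin{lemm}\label{singular}
Let $\Psi(s)$ be real and smooth, with a critical point $s_*$. Let $\alpha(s,\lambda)$ be classical of order $0$ and compactly supported in $s$, with $\alpha_0\ge0$ and $\alpha_0(s_*)>0$. Then for every $\eta\in\R$ the distribution
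\[
\Re\Big\{e^{i\eta}\int\!\!\int_1^\infty e^{i\lambda(\Psi(s)-t)}\lambda^{1/2}\alpha\,d\lambda\,ds\Big\}
\]
is singular at $v=\Psi(s_*)$.
\end{lemm}

\begin{proof}
Suppose it is smooth near $v$. Multiply it by a cutoff $\rho\ge0$ supported near $v$, with $\rho(v)=1$. The Fourier transform of the product decays rapidly. As $\lambda\to+\infty$, it equals $\pi e^{i\eta}\lambda^{1/2}(\hat\mu(\lambda)+O(\lambda^{-1}))$, where $\mu$ is the push-forward of $\rho(\Psi)\alpha_0\,ds$ by $\Psi$. So $\hat\mu(\lambda)=O(1/|\lambda|)$, for both signs of $\lambda$ because $\mu$ is real. Since $\mu\ge0$, testing against a Fej\'er kernel gives
\[
\mu([v-\delta,v+\delta])\le C\delta\int_{|\lambda|\le1/\delta}|\hat\mu|\,d\lambda=O(\delta\log(1/\delta)).
\]
But $\Psi-v=O((s-s_*)^2)$, so the left side is at least $c\delta^{1/2}$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}(b) and (c)}
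We first check that $H$ is negative definite along the loops of Lemma \ref{loops}. Put $\xi_i=\pa s_i/\pa\phi_0$, so that $\xi_0=0$ and $\xi_i>0$ for $1\le i\le j$. Differentiating the law of reflection gives
\[
H(\xi_1,\dots,\xi_{j-1})^T=(0,\dots,0,-m_j\xi_j)^T .
\]
The off-diagonal entries $m_i$ of $H$ are positive. By the Perron--Frobenius theorem, its largest eigenvalue has an eigenvector with positive entries. Pairing the last equation with this vector shows that the eigenvalue is negative.

Apply Lemma \ref{reduce} to these loops and to their reversals, which have the same $\Psi_j$ and $\alpha_0$. For each $j\ge j_0$, this shows that the contribution of the orbits of type $(1,j)$ to $w$ has the form $\sigma_j$ given in Theorem \ref{main}. The constant is $\frac2\pi(2\pi)^{-1/2}=(2/\pi^3)^{1/2}$.

If $j\notin\E(\Omega)$, there are no other terms in Proposition \ref{BBprop} for $I=[t_j,T_j]$. This proves (b). The distribution $\sigma_j$ is smooth away from the critical values of $\Psi_j$, and it is singular at each of them by Lemma \ref{singular}. This proves (c). \qed

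\subsection{Proof of Corollary \ref{spectral}}
Let $\Omega$ and $\Omega'$ be isospectral. They have the same perimeter, by the heat trace expansion. Let $G$ be the set of large $j\notin\E(\Omega)$ for which $[t_j,T_j]$ does not meet $Z(\Omega')$. Its complement is sparse, by Theorem \ref{main}(a) and Lemma \ref{sparse}.

Let $j\in G$ and $v\in\{t_j,T_j\}$. The common wave trace is singular at $v$. By Proposition \ref{BBprop} and Lemma \ref{bounded} for $\Omega'$, the number $v$ is the length of an orbit of $\Omega'$ of some type $(1,j')$. Comparing \eqref{lengths} for the two tables gives
\[
j'=\mu j+O(1/j),\qquad \mu=(L'/L)^{3/2}.
\]
The set $G$ contains infinitely many pairs of consecutive integers, so $\mu$ is an integer. By symmetry, $1/\mu$ is an integer too. Hence $\mu=1$, and $j'=j$ for large $j$.

Thus $[t_j,T_j]\subset[t_j',T_j']$ for large $j\in G$. Exchanging the tables, we get equality for all $j$ outside a sparse set. If such a $j$ is not exceptional for either table, then the two sets of lengths agree by Theorem \ref{main}(c). Finally, $T_j=T_j'$ for infinitely many $j$ implies that $c_k=c_k'$ for all $k$. \qed

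\section{Prescribing coincidences}\label{coincidences}

\noindent Let $d(\theta)=h(\theta)+h(\theta+\pi)$ be the width function. Bouncing ball orbits correspond to critical points $\theta$ of $d$, which we call their directions. The $p$-fold iterate of such an orbit has type $(p,2p)$ and length $2p\,d(\theta)$. From now on $p\in\{2,3\}$ and $r_p=6/p$. The $p$-fold iterate of a diameter of a circle of radius $r_p$ has length $24$.

\subsection{A model table}

\begin{lemm}\label{model}
There exist a table $h_*$ of perimeter $24$, a $C^K$-neighborhood $\U$ of $h_*$ among tables of perimeter $24$, a number $\epsilon_0>0$, and open arcs $J_p$ contained in closed arcs $A_p$, with the following properties.
\begin{enumerate}
\item[(i)] The four arcs $A_p$, $A_p+\pi$ are disjoint; we call their union $A$. We have $h_*=r_p$ on $J_p\cup(J_p+\pi)$, and $h_*\ge r_p$ on $A_p\cup(A_p+\pi)$.
\item[(ii)] Let $h\in\U$. A periodic orbit of $h$ with length in $(24-\epsilon_0,24)$ either has type $(1,j)$ with $j\ge j_0$, or is the $p$-fold iterate of a bouncing ball orbit with direction in the interior of $A_p$.
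\item[(iii)] These iterates belong to a smooth family of loops with $2p$ chords, based on $A_p\cup(A_p+\pi)$, along which $H$ is negative definite.
\end{enumerate}
\end{lemm}

\begin{proof}
\emph{Step 1.} Choose unit vectors $e_2,e_3$ with $e_2\cdot e_3=3/5$. The four points $\pm r_pe_p$ lie in the interiors of the sides of the parallelogram $\{|X\cdot e_p|\le r_p,\ p=2,3\}$, whose perimeter is $25$. Their convex hull has perimeter less than $6\pi<24$. Both polygons are Hausdorff limits of tables whose boundaries agree with the circle $|X|=r_p$ near $\pm r_pe_p$. The perimeter is linear in $h$. So a convex combination of two such support functions gives a table $h_0$ of the same kind with perimeter $24$.

The only periodic orbits of $h_0$ with all vertices among the four points are the iterates of the two diameters. Indeed, suppose a chord goes from a point $X$ of one pair to a point $Y$ of the other. The normal at $Y$ is the line through $Y$ and the origin. The next vertex lies on the other side of this line, so it is $-X$. The line is then both a median and an angle bisector of the triangle $X,Y,-X$. Hence $X\perp Y$, which is false.

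\emph{Step 2.} We claim the following for all sufficiently small arcs $A_p$ around the directions $e_p$, and all $h$ sufficiently close to $h_0$ in $C^K$:
\begin{quote}
$(*)$ A periodic orbit with at most $n_0$ chords, all vertices in $A$, and length in $[23,25]$ is the $p$-fold iterate of a bouncing ball orbit with direction in $A_p$.
\end{quote}
By Step 1, Lemma \ref{bounded} and compactness, such an orbit is close to the $p$-fold iterate of the diameter through $\pm r_pe_p$. At that diameter, the derivative $S$ of $\beta^2$ is unipotent, as it is for a circle. Let $z_i=\beta^{2i}(z_0)$ be points of our orbit, so that $z_p=z_0$. Then
\[
0=\sum_{i<p}(z_{i+1}-z_i)=\Big(\sum_{i<p}S^i+o(1)\Big)(z_1-z_0).
\]
The matrix is invertible, so $z_1=z_0$. This proves $(*)$.

At an iterated diameter of a circle of radius $r$, the quadratic form of $H$ is $-(2r)^{-1}\sum_i(\xi_i-\xi_{i-1})^2$ with $\xi_0=\xi_{2p}=0$. It is negative definite. So (iii) holds for small arcs and $h$ close to $h_0$, by the implicit function theorem. Fix such arcs, on which $h_0=r_p$.

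\emph{Step 3.} Choose $J_p$ with closure in the interior of $A_p$. Let $h_1$ be $h_0$ plus a small function of mean zero, which vanishes on the closures of $J_p$ and $J_p+\pi$ and is positive on the rest of $A$. Let $\mathcal X$ be the Fr\'echet space of smooth functions of mean zero that vanish on $A$. We claim that for generic small $g\in\mathcal X$, the table $h_1+g$ has no orbit of length $24$ with at most $n_0$ chords and a vertex outside $A$. This is a transversality argument of the kind used in \cite{PS}.

Suppose $\gamma$ is such an orbit of $h_1+g$, with $n$ chords. Choose $u\in\mathcal X$ for which \eqref{variation} is nonzero, and regard $\LL_n$ as a function of the table and of the angles $\theta_i$. The derivative of $\LL_n$ in the direction $u$ is nonzero on a small closed neighborhood $\mathcal G\times C$ of $(g,\gamma)$, with $C$ compact. The set of $g'\in\mathcal G$ having an orbit of length $24$ in $C$ is closed. On any line $\tau\mapsto g'+\tau u$, it consists of critical values of the function $\tau$ on the smooth hypersurface $\{\LL_n=24\}$. By Sard's theorem it is nowhere dense. Countably many such neighborhoods suffice, so Baire's theorem gives the claim.

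Let $h_*=h_1+g$ for such a $g$. By $(*)$, each orbit of $h_*$ with length $24$ and at most $n_0$ chords is a $p$-fold iterate with direction in $\overline{J_p}$. By compactness, for $h$ close to $h_*$, every orbit with at most $n_0$ chords and length close to $24$ has its vertices in the interior of $A$. Now $(*)$ and Lemma \ref{bounded} give (ii).
\end{proof}

We take $\U$ to be a ball, small enough that the constants of Lemmas \ref{loops} and \ref{bounded} are uniform on it.

\subsection{Proof of Theorem \ref{sharp}}
Write $E=\{j_1<j_2<\cdots\}$. Since $E$ is sparse, $j_k^{-1}=O(k^{-M})$ for every $M$. By \eqref{lengths}, there is a constant $C$ such that $0\le24-T_j\le Cj^{-2}$ for all $h\in\U$ and $j\ge j_0$.

Choose $\omega\in C_c^\infty(-1,1)$ of mean zero, with $\omega(0)=-1$ and $\omega'(0)=0$. Choose disjoint intervals in $J_2$ with centers $\vartheta_k$ and radii $ck^{-2}$. For $a$ in the compact convex set $\prod_{k\ge k_0}[0,Cj_k^{-2}]$, put
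\[
h_a=h_*+\frac14\sum_{k\ge k_0}a_k\,\omega\Big(\frac{\theta-\vartheta_k}{ck^{-2}}\Big).
\]
The $C^N$ norm of the $k$th term is $O(k^{2N}j_k^{-2})$, which is summable. So $a\mapsto h_a$ is continuous into $C^\infty$, and it takes values in $\U$ if $k_0$ is large. The table $h_a$ has a bouncing ball orbit with direction $\vartheta_k$, whose double iterate has length $24-a_k$.

The map $a\mapsto(24-T_{j_k}(h_a))_{k\ge k_0}$ is continuous and sends the set above to itself. By the Schauder--Tychonoff theorem, it has a fixed point. For the corresponding table, $T_{j_k}=24-a_k$ is the length of an orbit of type $(2,4)$ for every $k\ge k_0$.

Let $j\in E$ be large. The triple iterates in Lemma \ref{model}(ii) have length at least $24$, by (i). So near $[t_j,T_j]$, the difference $w-\sigma_j$ is the contribution of the double iterates alone. By Lemma \ref{model}(iii) and Lemma \ref{reduce}, it has the form considered in Lemma \ref{singular}. Its phase has $T_j$ as a critical value, so it is singular there. \qed

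\section{Cancellation to infinite order}\label{cancellations}

\subsection{Wave invariants}
Call a periodic orbit nondegenerate if the corresponding critical points of $\LL_n$ are nondegenerate. In the setting of Lemma \ref{reduce}, this means that $\Psi''\ne0$. Let such an orbit have length $v$. Its contribution to $W$, summed over base points and orientations, has an expansion
\[
e^{i\lambda v}\sum_{k\ge0}b_k\lambda^{-k}.
\]
The next lemma is a version of the computation in \cite{Ze}.

\begin{lemm}\label{jets}
The coefficient $b_k$ depends only on the $(2k+2)$-jets of $h$ at the vertices. Suppose the orbit is a $p$-fold iterate as in Lemma \ref{model}, with direction $\theta_0$, and let $\Psi''$ be the second derivative in $\theta$ of its loop length at $\theta_0$. For $k\ge1$, adding $z(\theta-\theta_0)^{2k+2}$ to $h$ near $\theta_0$ changes $b_k$ by
\begin{equation}\label{slope}
-2p\,(2k+1)!!\;i^k\,z\,(\Psi'')^{-k-1}\,b_0 .
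\end{equation}
\end{lemm}

\begin{proof}
In the stationary phase expansion \cite[Theorem 7.7.5]{Ho}, $b_k$ involves derivatives of $\LL_n$ of order at most $2k+2$, and derivatives of $A_{n,m}$ of order at most $2(k-m)$. By Proposition \ref{BBprop}(i), the latter involve at most $2k+1$ derivatives of $q$. This proves the first claim.

The perturbation changes the $(2k+2)$-jet of $q$ only by the normal displacement $z(\theta-\theta_0)^{2k+2}$. So it changes the $(2k+2)$-jet of $\LL_{2p}$ by $P=2z\sum(\theta_i-\theta_0)^{2k+2}$, summed over the $p$ visits to this vertex. Derivatives of the phase of order $2k+2$ enter $b_k$ through a single term. At each critical point, the resulting change in $b_k/b_0$ is
\[
\frac{i}{(k+1)!}\Big(\frac i2\langle\mathsf H^{-1}\pa,\pa\rangle\Big)^{k+1}P,
\]
where $\mathsf H$ is the full Hessian of $\LL_{2p}$. By the Schur complement formula, the diagonal entry of $\mathsf H^{-1}$ at each of the $p$ visits is $1/\Psi''$, in the variables $\theta_i$. This gives \eqref{slope}.
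\end{proof}

We now show that four very degenerate bouncing ball orbits can be perturbed to produce any prescribed singularity.

\begin{lemm}\label{canceller}
Let $h\in\U$, $N\ge1$ and $v\in(24-\epsilon_0,24)$. For each of the four indices $u=(p,\pm)$, suppose that there is a point $\theta_u\in J_p$ such that $h=r_p$ near $\theta_u+\pi$ and
\[
h(\theta)=\frac v{2p}-r_p\pm c_u(\theta-\theta_u)^{2N+4}\quad\text{near }\theta_u,\qquad c_u>0 .
\]
Let $(\hat b_k)_{k\ge0}$ be any sequence of complex numbers. Then there is a smooth function $f$, arbitrarily small in $C^{2N+2}$ and supported arbitrarily close to the points $\theta_u$, such that:
\begin{enumerate}
\item[(i)] the width functions of $h$ and $h+f$ have the same critical points and the same values at them;
\item[(ii)] for $h+f$, the four iterates with directions $\theta_u$ are nondegenerate, have length $v$, and together contribute $e^{i\lambda v}\sum\hat b_k\lambda^{-k}$ to $W$.
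\end{enumerate}
\end{lemm}

\begin{proof}
Near $\theta_u$, write $\theta$ for $\theta-\theta_u$. We look for $f=\epsilon\psi_u$ there, where $\epsilon>0$ is small and $\psi_u$ has Taylor series $\sum_{k\ge0}z_{u,k}\theta^{2k+2}$. The $z_{u,k}$ are real, and $\pm z_{u,0}>0$. For $p=3$ we simply take $\psi_u=\pm\theta^2$. Let $b_{u,k}$ be the coefficients of the $u$th iterate.

\emph{Size of the first coefficients.} Let $k\le N$. By Lemma \ref{jets}, in computing $b_{u,k}$ we may drop the term $c_u\theta^{2N+4}$ and the terms of $\psi_u$ of degree greater than $2k+2$. For $\epsilon=0$ the two pieces of boundary are then concentric circular arcs, and all the loops are iterated diameters of length $v$. By the first variation formula,
\[
\Psi=v+\epsilon\big(2p\,\psi_u+O(\epsilon)\big).
\]
The bracket is smooth in $\epsilon$ and vanishes to second order at $\theta=0$. The amplitude in Lemma \ref{reduce} is also smooth in $\epsilon$. Applying stationary phase with large parameter $\epsilon\lambda$, we obtain
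\begin{equation}\label{sizes}
b_{u,0}=(-1)^pe^{i\pi/4}e^{\pm i\pi/4}\,|\epsilon z_{u,0}|^{-1/2}\big(C_p+O(\epsilon)\big),\qquad b_{u,k}=O(\epsilon^{-k-1/2}).
\end{equation}
Here $C_p>0$, and the last bracket in the formula for $b_{u,0}$ is real. These estimates are uniform when $z_{u,0},\dots,z_{u,k}$ are bounded and $z_{u,0}$ is bounded away from zero. The phases of $b_{u,0}$ for $u=(2,-),(2,+),(3,-),(3,+)$ are $1,i,-1,-i$.

\emph{Solving $\sum_ub_{u,k}=\hat b_k$.} For $k=0$, the real part of this equation involves only the unknown $z_{(2,-),0}$, and the imaginary part involves only $z_{(2,+),0}$. For small $\epsilon$, the intermediate value theorem gives a solution with $|z_{(2,\pm),0}|=(C_2/C_3)^2+o(1)$.

Now let $k\ge1$, and suppose the coefficients of lower degree have been chosen. By \eqref{slope}, the sum $\sum_ub_{u,k}$ is affine in the two real unknowns $z_{(2,\pm),k}$. Their coefficients are nonzero real multiples of $i^{k+1}$ and $i^k$. So there is a unique real solution, and it does not disturb the earlier equations. For $k\le N$ these coefficients have size comparable to $\epsilon\cdot\epsilon^{-k-1}\cdot\epsilon^{-1/2}$. By \eqref{sizes} and induction, $z_{u,k}=O(1)$ as $\epsilon\to0$ for $k\le N$.

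\emph{Construction of $f$.} By Borel's lemma, there is a smooth function with Taylor series $\sum_{k>N}z_{u,k}\theta^{2k+2}$ and $C^{2N+2}$ norm at most $1$. Add $\sum_{k\le N}z_{u,k}\theta^{2k+2}$ to it to get $\psi_u$. Then $\psi_u$ is bounded in $C^{2N+2}$ and $\psi_u'=2z_{u,0}\theta+O(\theta^3)$, uniformly in $\epsilon$. So $\psi_u'$ has the sign of $\pm\theta$ on an interval $|\theta|\le\delta$, where $\delta$ is independent of $\epsilon$ and as small as we like.

Near $\theta_u$ put $f=\epsilon\chi\psi_u$, where $\chi$ is supported in $|\theta|<\delta$ and equals $1$ on $|\theta|\le\delta/2$. On $|\theta|\le\delta/2$, both $h'$ and $f'$ have the sign of $\pm\theta$. On $\delta/2\le|\theta|\le\delta$, the term $h'$ dominates when $\epsilon$ is small. This proves (i). Finally, $\|f\|_{C^{2N+2}}=O(\epsilon)$.
\end{proof}

\subsection{Silencing one interval}
Call $h\in\U$ \emph{admissible} if, for $p=2,3$, the following two conditions hold:
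\begin{itemize}
\item $h=r_p$ on $J_p'\cup(J_p'+\pi)$ for some open arc $J_p'\subset J_p$;
\item the critical values of $2p\,d$ on $A_p$ do not accumulate at $24$ from below.
\end{itemize}
The table $h_*$ is admissible.

\begin{prop}\label{step}
Let $h$ be admissible, let $F$ be a finite set of angles, and let $N\ge K$. For every sufficiently large $j$ there is an admissible $\tilde h$ with the following properties. It equals $h$ near $F$, and $\|\tilde h-h\|_{C^N}=O(1/j)$. Only finitely many periodic orbits of $\tilde h$ have length in
\[
I=[t_j-j^{-4},\,T_j+j^{-4}].
\]
They are all nondegenerate, they have length $t_j$ or $T_j$, and their total contribution to $W$ is $O(\lambda^{-\infty})$.
\end{prop}

\begin{proof}
Shrink $J_p'$ so that it avoids $F$. Let $x(\theta)$ be the Lazutkin coordinate of $h$, and put $c=L^3/24$, computed for $h$.

\emph{Step 1: degenerate bouncing ball orbits.} Choose four functions $\omega_{p,e}\in C_c^\infty(J_p')$, for $p=2,3$ and $e=1,2$, with disjoint supports. We require each to have mean zero and finitely many critical values. We also require each to have exactly two critical points $\theta_{p,e,\pm}$ with value $-1$, near which it equals $-1\pm(\theta-\theta_{p,e,\pm})^{2N+4}$. These choices do not depend on $j$. For $a\in[0,2cj^{-2}]^2$, put
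\[
h_a=h+\sum_{p,e}\frac{a_e}{2p}\,\omega_{p,e}.
\]
The $p$-fold iterates with directions $\theta_{p,e,\pm}$ have length $24-a_e$.

\emph{Step 2: reducing to two polygons.} Choose disjoint closed arcs $B,B'$ with $B\cap(A\cup F)=\emptyset$, and a nonzero $\chi\ge0$ supported in the interior of $B$. Choose $x_*$ so that the eight numbers $x(\theta_{p,e,\pm})$ are at distance at least $1/(40j)$ from the lattice $\Gamma=x_*+(2j)^{-1}\Z$. This is possible because each of them excludes a tenth of the values of $x_*$. Put $M=N+1$ and
\[
g=\chi\cdot\big(\cos2\pi j(x-x_*)-\gamma_j\big),\qquad h_{a,\tau}=h_a+\tau j^{-M}g,\qquad0\le\tau\le1 .
\]
The constant $\gamma_j=O(1/j)$ is chosen so that $\int g\,d\theta=0$. These tables are $O(1/j)$-close to $h$ in $C^N$, so they lie in $\U$. Their Lazutkin coordinates differ from $x$ by $O(j^{-2})$, and for $\tau=0$ this also holds with derivatives.

Consider loops based on $B'$, and use $x$ as the coordinate of the base point. By \eqref{variation},
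\[
\pa_\tau\Psi_j\big|_{\tau=0}=j^{-M}\sum_{i=1}^{j-1}2g(\theta_i)\sin\phi_i .
\]
By \eqref{vertices}, we have in $C^2$
\[
x(\theta_i)=x+i/j+O(j^{-2}),\qquad 2\sin\phi_i=j^{-1}m(x+i/j)+O(j^{-2}),
\]
where $m$ is a fixed smooth positive function. So the sum equals $c'\cos2\pi j(x-x_*)$, where $c'=\int\chi m\,dx>0$, plus an error whose $k$th derivative is $O(j^{k-1})$ for $k\le2$.

By Lemma \ref{loops}, $\Psi_j$ is $O(j)$ in $C^4$ as a function of $(\tau,x)$. Now fix $\tau=j^{-M-2}$. Apply Taylor's formula in $\tau$, and apply Lemma \ref{flat} to $h_a$. On $B'$ we obtain, uniformly in $a$,
\[
\Psi_j=\text{const}+j^{-2M-2}\big(c'\cos2\pi j(x-x_*)+R\big),\qquad R'=O(1),\quad R''=O(j).
\]
Thus, away from the ends of $B'$, the function $\Psi_j$ has exactly one critical point within $O(j^{-2})$ of each point of $\Gamma$. These critical points are nondegenerate, and there are no others.

By \eqref{vertices}, the vertices of an orbit of type $(1,j)$ lie within $O(j^{-2})$ of a coset of $j^{-1}\Z$. Each vertex is a critical point of $\Psi_j$, and it determines the orbit up to reversal. So $h_{a,\tau}$ has exactly two orbits of type $(1,j)$. They are nondegenerate and have lengths $t_j<T_j$. Their vertices lie within $O(j^{-2})$ of $\Gamma$, so they avoid the points $\theta_{p,e,\pm}$.

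\emph{Step 3: matching the lengths.} By \eqref{lengths}, both $24-T_j$ and $24-t_j$ equal $cj^{-2}+O(j^{-4})$, and they depend continuously on $a$. By Brouwer's theorem, we can choose $a$ so that
\[
a_1=24-T_j,\qquad a_2=24-t_j .
\]

We list the orbits with length in $I$, using Lemma \ref{model}(ii). Orbits of type $(1,j')$ with $j'\ne j$ have lengths at distance at least a constant times $j^{-3}$ from $I$. The critical values of $2p\,d$ on $A_p$ are of two kinds. Those inherited from $h$ are either at least $24$ or bounded away from $24$, by admissibility. The others have the form $24+a_e\nu$, where $\nu$ is a critical value of $\omega_{p,e}$. Unless $\nu=-1$, they are at distance at least a constant times $j^{-2}$ from $I$.

So the only lengths in $I$ are $t_j$ and $T_j$. Each is the length of one polygon and of four iterates, and these iterates satisfy the hypotheses of Lemma \ref{canceller}.

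\emph{Step 4: cancellation.} Now $j$ is fixed. Apply Lemma \ref{canceller} with $v=t_j$ and with $v=T_j$, taking $\hat b_k$ to be the negatives of the coefficients of the corresponding polygon. Choose the supports to avoid $F$ and the vertices of the two polygons. Restore the perimeter to $24$ by adding a multiple of a fixed bump function, supported in $B$ away from those vertices. Call the result $\tilde h$.

This last perturbation can be taken as small as we like in $C^{2N+2}$. The two polygons and their coefficients are unchanged. Since $\Psi_j$ is a Morse function, they remain the only orbits of type $(1,j)$. The other polygonal lengths stay outside $I$, and the critical values of $d$ on $A_p$ are unchanged. So the ten orbits of Step 3 are still the only ones with length in $I$. They are now nondegenerate, and their contributions cancel to all orders.

Finally, $\tilde h$ is admissible. We have added only finitely many critical values, and $\tilde h=r_p$ on a subarc of $J_p'$ and on its antipode.
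\end{proof}

\subsection{Proof of Theorem \ref{silent}}
Starting from $h_*$, we apply Proposition \ref{step} repeatedly. This gives tables $h^{(k)}$, integers $j_1<j_2<\cdots$, and intervals $I_k\subset(0,24)$. At the $k$th step we take $N=K+k$, and we let $F$ be the set of vertices of all orbits with length in $I_1\cup\dots\cup I_{k-1}$.

The orbits of $h^{(k)}$ with length in $I_k$ are nondegenerate and finite in number, and their lengths lie in the interior of $I_k$. The number of chords of an orbit with length in $I_k$ is bounded uniformly on $\U$. By compactness and the implicit function theorem, there is $\eta_k>0$ with the following property. Suppose $h\in\U$ is $\eta_k$-close to $h^{(k)}$ in $C^K$, and has the same infinite jets as $h^{(k)}$ at the vertices of these orbits. Then $h$ has exactly the same periodic orbits with length in $I_k$, and the same $t_{j_k}$ and $T_{j_k}$. By Lemma \ref{jets}, these orbits also have the same coefficients.

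Let $\eta_0$ be the radius of $\U$. Choose $j_k$ so large that the $k$th perturbation has $C^{K+k}$ norm less than $2^{-k-1}\min(1,\eta_0,\dots,\eta_{k-1})$. Then $h^{(k)}$ converges in $C^\infty$ to a table $h\in\U$. For every $k$, this table is $\eta_k$-close to $h^{(k)}$ and has the same jets at the relevant vertices. Proposition \ref{BBprop} with $I=I_k$ therefore holds with $W=O(\lambda^{-\infty})$. So $w$ is smooth near $I_k\supset[t_{j_k},T_{j_k}]$ for every $k$. \qed

\section{A check on the constants}\label{disc}

\noindent The following formal computation is not used in any proof. For the unit disc, put $\phi=\pi/j$. Then $h=1$, $\Psi_j=2j\sin\phi$ and $|\pa_s\pa_{s'}\Psi_j|=\sin\phi/(2j)$. So $\sigma_j$ corresponds to the term
\begin{equation}\label{discterm}
4\Big(\frac{\lambda}{\pi j}\Big)^{1/2}\sin^{3/2}\phi\;\cos\Big(2j\lambda\sin\phi+\frac{\pi j}2+\frac\pi4\Big)
\end{equation}
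in the density $\sum_k\delta(\lambda-\lambda_k)$. On the other hand, the zeros of the Bessel function $J_m$ are asymptotically given by
\[
\Phi+\frac\pi4\in\pi\N,\qquad \Phi=\sqrt{\lambda^2-m^2}-m\arccos(m/\lambda).
\]
Poisson summation in both indices produces the terms $\frac2\pi\int\pa_\lambda\Phi\;e^{2ij(\Phi+\pi/4)+2\pi im}\,dm$ and their conjugates. The stationary point is $m=\lambda\cos\phi$, where $\pa_\lambda\Phi=\sin\phi$ and $\pa_m^2\Phi=(\lambda\sin\phi)^{-1}$. Stationary phase gives \eqref{discterm} again.

\end{document}
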